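# Symbiotic branching in Laplace duality: scaling limits and the critical correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the symbiotic branching model with branching rate $\gamma$ and noise correlation $\rho$. In dimension one we prove that its diffusive rescalings converge for every $\rho\in(-1,1)$. Previously this was known only for $\rho<0$, which excludes mutually catalytic branching. We also obtain convergence in dimension two for $\rho>0$, and in dimension $d\ge3$ for $\rho>\cos\frac{2\pi}{d+2}$ and large $\gamma$. The limit is self-dual, self-similar and independent of $\gamma$, and its two types occupy disjoint sets. The threshold is sharp: for $d\ge3$ and $0\le\rho<\cos\frac{2\pi}{d+2}$, at every rate, the types can coexist and the limit is the heat flow. Convergence comes from a Laplace duality between copies of the model at different scales, whose symbols agree only after averaging over shifts in space and time.

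## 1. Introduction

### 1.1. Motivation and agenda

The symbiotic branching model of Etheridge and Fleischmann [7] describes two migrating populations, each branching at a rate proportional to the local density of the other:

$$
\begin{aligned}
du_t(x)&=\mathcal Au_t(x)\,dt+\sqrt{\gamma u_t(x)v_t(x)}\,dB^1_t(x),\\
dv_t(x)&=\mathcal Av_t(x)\,dt+\sqrt{\gamma u_t(x)v_t(x)}\,dB^2_t(x),
\end{aligned}\qquad x\in S. \tag{1.1}
$$

Here $S$ is $\mathbb Z^d$ or $\mathbb R$, and $\mathcal A$ is half the Laplacian of $S$. The noises $B^1,B^2$ are white in space and have correlation $\rho$. The case $\rho=0$ is the mutually catalytic branching model of Dawson and Perkins [4]. The endpoints $\rho=-1$ and $\rho=1$ contain the stepping stone and parabolic Anderson models. Throughout we take $|\rho|<1$.

Two basic questions have been answered only for part of this range.

The first is whether (1.1) has a diffusive scaling limit. On $\mathbb R$, rescaling amounts to letting $\gamma\to\infty$. Blath, Hammer and Ortgiese [2] constructed the limit for $\rho<0$. In the same range, Hammer and Ortgiese [10] treated lattice approximations, and Hammer, Ortgiese and Völlering [11] studied the interface between the types. These works use second moments that stay bounded as $\gamma\to\infty$, and this fails for $\rho\ge0$; see Blath, Döring and Etheridge [1]. In the plane, a continuum model with $\rho=0$ and small $\gamma$ was constructed in [3].

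The second question is whether two finite populations can both keep positive mass as $t\to\infty$. On $\mathbb Z^d$ this is possible exactly when $d\ge3$, both for $\rho=0$ [4] and for $\rho<0$ [6]; see [13] for the infinite-rate model. For $\rho>0$ and $d\ge3$, second moments give coexistence when $\gamma$ is small. By analogy with the parabolic Anderson model, coexistence has been expected to fail for large $\gamma$; see the discussions in [1, 5, 6].

To the best of our knowledge, the one-dimensional scaling limit for $\rho\ge0$ and coexistence at large rates for $\rho>0$ have both remained open.

We approach the scaling limit from the viewpoint of Foucart and Vidmar [9]. They encode a process by its *Laplace symbol*, the action of its generator on exponentials, and they integrate a symmetry of symbols into a duality of semigroups. One feature of their method matters here: the integration is carried out for stopped processes, with explicit boundary terms [9, Section 5.1]. No moments of the unstopped processes are needed. Their Lyapunov functions, which are mixtures of duality functions [9, Sections 3.3 and 6], resemble the harmonic part of ours (Remark 3.1).

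We have three objectives.

1. To control how much the two types mix at each scale, using functionals of fractional degree.
2. To deduce an approximate Laplace duality between rescaled copies of (1.1), and from it their convergence.
3. To find the correlation above which strong noise destroys coexistence.

### 1.2. Main results and article structure

Set
$$\rho_d:=\cos\frac{2\pi}{d+2},$$
so that $\rho_2=0$, $\rho_3=(\sqrt5-1)/4$ and $\rho_4=1/2$. Table 1 summarizes the results. "Segregated" refers to a random limit, depending only on $d$, $\rho$ and the initial profile, in which almost every point carries exactly one type.

| space | correlation | rate | diffusive limit | finite populations |
|---|---|---|---|---|
| $\mathbb Z$ or $\mathbb R$ | any | any | segregated | |
| $\mathbb Z^2$ | $\rho>0$ | any | segregated | |
| $\mathbb Z^d$, $d\ge3$ | $\rho>\rho_d$ | large | segregated | never coexist |
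| $\mathbb Z^d$, $d\ge3$ | $0\le\rho<\rho_d$ | any | heat flow | can coexist |

*Table 1. The regimes treated in this paper.*

Section 2 fixes notation and recalls known facts. Section 3 achieves the first objective (Proposition 3.3).

Section 4 achieves the second. The approximate duality is Proposition 4.2, convergence is Theorem 4.4, and Theorem 4.5 identifies the one-point law of the limit. Corollary 4.6 shows that in dimension one the interface at each fixed time is a single point, with an explicit law.

Section 5 achieves the third (Theorem 5.1). In particular, the expected transition in $\gamma$ does not occur for $0<\rho<\rho_d$.

Several ingredients are borrowed.

- The exact self-duality of (1.1) is due to Mytnik [14] for $\rho=0$ and to [7] in general.
- The use of Brownian motion in a wedge, and of its critical moment, comes from [4, 1].
- Mollified duality combined with separation of types is used for uniqueness in [2].
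- The threshold $\rho_d$ is where the critical moment equals $1+2/d$. This exponent also governs weak disorder for directed polymers [12].

The new steps are the functionals of Section 3 and the spatial averaging in Proposition 4.2.

## 2. Preliminaries

### 2.1. Notation and conventions

On $\mathbb Z^d$ we take $\mathcal Af(x)=\frac12\sum_{|y-x|=1}(f(y)-f(x))$. On $\mathbb R$ we take $\mathcal Af=f''/2$ and $d=1$, and $\sum_x$ then means Lebesgue integration. The semigroup and kernel of $\mathcal A$ are $P_t$ and $p_t$. The Gaussian kernel on $\mathbb R^d$ is $g_t$.

We use the standard bounds $p_t(x)\le p_t(0)\le Ct^{-d/2}$ and $p_t(0)\le Cp_{2t}(0)$ for $t>0$. We also use, for every $m>0$,
$$c\,t^{-d/2}\mathbf 1_{\{|x|^2\le t\}}\le p_t(x)\le C_m\,t^{-d/2}(1+|x|^2/t)^{-m},\qquad t\ge1. \tag{2.1}$$

Define $\alpha\in(0,\pi/2)$ by $\cos2\alpha=-\rho$, and put $p_*:=\pi/(2\alpha)$. Then $p_*>1$ decreases in $\rho$, and
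$$p_*=2\iff\rho=0,\qquad p_*=1+2/d\iff\rho=\rho_d .$$

We identify a pair $z=(u,v)\in[0,\infty)^2$ with the point $ue^{i\alpha}+ve^{-i\alpha}$ of the wedge $\mathbb K:=\{|\arg z|\le\alpha\}$. With $w:=u+v$ we have $w\cos\alpha\le|z|\le w$. Pairs of functions and pairs of measures are treated likewise.

The symmetric bilinear form
$$z\diamond\tilde z:=z\tilde u+\bar z\tilde v=e^{i\alpha}(u\tilde u+v\tilde v)+e^{-i\alpha}(u\tilde v+v\tilde u)$$
satisfies $\operatorname{Re}(z\diamond\tilde z)=w\tilde w\cos\alpha$ and $|z\diamond\tilde z|\le w\tilde w$. For a pair of measures $Z$ and a pair of nonnegative functions $\phi$, put
$$\mathsf e(Z,\phi):=\exp\Big(-\int\phi(x)\diamond Z(dx)\Big),\qquad |\mathsf e|\le1 .$$

A *test pair* is a pair $\phi=(\phi_1,\phi_2)$ of nonnegative functions in $C_c(\mathbb R^d)$. It is *separated* if $\phi_1\phi_2\equiv0$.

**Lemma 2.1.** *The law of a random pair $Z$ of Radon measures on $\mathbb R^d$ is determined by the values $\mathbb E\,\mathsf e(Z,\phi)$ on test pairs. Among laws carried by absolutely continuous pairs, separated test pairs suffice.*

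*Proof.* The bounded functions $\mathsf e(\cdot,\phi)$ generate the Borel $\sigma$-field. They are closed under products and, by swapping $\phi_1$ and $\phi_2$, under conjugation. The first claim follows by a monotone class argument.

For the second, take a continuous $1$-periodic $\eta\ge0$ with mean one that vanishes on $[1/2,1]$. The pairs $\phi^n(x):=(\phi_1(x)\eta(nx_1),\,\phi_2(x)\eta(nx_1+\tfrac12))$ are separated. By the Riemann–Lebesgue lemma, $\mathsf e(Z,\phi^n)\to\mathsf e(Z,\phi)$ whenever $Z$ is absolutely continuous. ∎

### 2.2. The model and its self-duality

A state is *tempered* if it grows more slowly than every exponential, and *rapid* if it decays faster than every exponential. A *finite state* is a nonzero summable state on $\mathbb Z^d$, or a nonzero bounded rapid state on $\mathbb R$. We write $z_t=(u_t,v_t)$ and $\lambda_t:=\gamma u_tv_t$.

**Theorem A** ([4, 14, 7]). *For tempered $z_0$, (1.1) has a nonnegative solution, which is unique in law and Markov. Tempered, rapid and finite states remain so. If $\tilde z$ is a solution with the same parameters and rapid $\tilde z_0$, then*
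$$\mathbb E\exp\Big(-\sum_x z_t(x)\diamond\tilde z_0(x)\Big)=\mathbb E\exp\Big(-\sum_x z_0(x)\diamond\tilde z_t(x)\Big). \tag{2.2}$$
*Let $\psi\ge0$ be bounded, and compactly supported unless $z_0$ is finite. Then the two coordinates of*
$$\xi_s:=\sum_yP_{t-s}\psi(y)\,z_s(y),\qquad s\le t, \tag{2.3}$$
*are continuous square-integrable martingales. Both have bracket $\int_0^s\sum_y(P_{t-r}\psi)^2\lambda_r\,dr$, and their correlation is $\rho$. This also holds for $\psi=\delta_x$.*

By the choice of $\alpha$, the complex martingale $\xi$ is conformal:
$$d\langle\xi,\xi\rangle_s=0,\qquad d\langle\xi,\bar\xi\rangle_s=2(1-\rho^2)\sum_y(P_{t-s}\psi(y))^2\lambda_s(y)\,ds. \tag{2.4}$$
So $\xi$ is a planar Brownian motion whose clock stops no later than the hitting time of $\partial\mathbb K$. Three consequences will be used.

- **(a)** $\mathbb E\varphi(\xi_t)=\varphi(\xi_0)$ for bounded continuous $\varphi$ on $\mathbb K$ that are harmonic in the interior.
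- **(b)** $\mathbb E|\xi_t|^r\le|\xi_0|^r/\cos(r\alpha)$ for $0<r<p_*$, because $\operatorname{Re}\xi^r$ is a nonnegative local martingale.
- **(c)** For a finite state, the total masses $(U_t,V_t):=\sum_xz_t(x)$ never equal $(0,0)$, and they converge to a nonzero limit.

For a finite state put $W_t:=U_t+V_t$ and $\Lambda_t:=\int_0^t\sum_x\lambda_s(x)\,ds$. For $K>W_0$ let $\sigma:=\inf\{t:W_t=K\}$. Since $\langle U\rangle=\Lambda$,
$$\mathbb P(\sigma<\infty)\le W_0/K,\qquad\mathbb E\Lambda_\sigma\le K^2. \tag{2.5}$$

**Lemma B** ([8, Lemma 4.4.10]). *Let $f$ on $[0,\infty)^2$ be absolutely continuous in each variable, with partial derivatives $f_1,f_2$ that are integrable on bounded sets. Then for a.e. $t$,*
$$f(t,0)-f(0,t)=\int_0^t(f_1-f_2)(s,t-s)\,ds .$$

## 3. Lyapunov functionals of fractional degree

### 3.1. A drift identity

Fix $q\in(1,2]$, with $q=2$ if $S=\mathbb R$. Define on $\mathbb K$
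$$a(z):=\operatorname{Re}z^q-\cos(q\alpha)|z|^q,\qquad b(z):=uv\,w^{q-2}.$$
With $\theta=\arg z$ we have
$$a(z)=2|z|^q\sin\tfrac{q(\alpha+\theta)}2\,\sin\tfrac{q(\alpha-\theta)}2,\qquad uv=|z|^2\,\frac{\sin(\alpha+\theta)\sin(\alpha-\theta)}{\sin^22\alpha}.$$
Hence there are constants $c_0,C_0>0$, depending only on $\rho$, such that
$$c_0b\le a\le C_0b. \tag{3.1}$$
The function $b$ increases in each of $u$ and $v$, and $\frac12(u\wedge v)w^{q-1}\le b\le(u\wedge v)w^{q-1}$.

Put
$$\chi:=-\tfrac12q^2(1-\rho^2)\cos(q\alpha),\qquad \nu:=1-\tfrac d2(q-1).$$
Then $\chi$ has the sign of $q-p_*$, and $\nu$ has the sign of $1+2/d-q$. For a finite state $z$ and $R>0$ set
$$A(z):=\sum_xa(z(x)),\qquad\Phi_R(z):=\int_0^RA(P_rz)\,dr,$$
$$J_R(z,y):=\int_0^R\sum_xp_r(x-y)^2|P_rz(x)|^{q-2}\,dr,\qquad D_R(z):=\gamma\sum_yu(y)v(y)J_R(z,y).$$

*Remark* 3.1. For $q<2$ one has $z^q=\Gamma(-q)^{-1}\int_0^\infty(e^{-yz}-1+yz)y^{-1-q}dy$. So the harmonic part of $\Phi_R$ is a compensated mixture of duality functions at the one-type dual states $(y\,p_r(\cdot-x),0)$, which evolve deterministically. This parallels the construction of Lyapunov functions in [9].

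**Lemma 3.2.** *For a finite initial state, $T<\infty$ and $\tau:=\sigma\wedge T$,*
$$\mathbb E\Phi_R(z_\tau)-\Phi_R(z_0)=\mathbb E\int_0^\tau\big(A(P_Rz_s)-A(z_s)+\chi D_R(z_s)\big)\,ds. \tag{3.2}$$

*Proof.* Fix $(t,x)$ and let $\xi_s=P_{t-s}z_s(x)$. Since $\operatorname{Re}z^q$ is harmonic and $\partial\bar\partial|z|^q=\frac{q^2}4|z|^{q-2}$, Itô's formula and (2.4) give, for $s_0\le s_1\le t$,
$$\mathbb Ea(\xi_{s_1\wedge\tau})-\mathbb Ea(\xi_{s_0\wedge\tau})=\chi\,\mathbb E\int_{s_0\wedge\tau}^{s_1\wedge\tau}|\xi_s|^{q-2}\sum_yp_{t-s}(x-y)^2\lambda_s(y)\,ds. \tag{3.3}$$
On the lattice, $0<|\xi_s|\le K$ for $s<t\wedge\tau$, so localization is removed by bounded and monotone convergence. On $\mathbb R$, $a$ is quadratic and $\xi$ is square integrable.

Take $s_0=(t-R)_+$ and $s_1=t$. Sum over $x$ and integrate over $t\in[0,T+R]$. The right side becomes $\chi\mathbb E\int_0^\tau D_R(z_s)ds$. The two terms on the left become the expectations of
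$$\int_0^\tau A(z_s)ds+\int_0^{T+R-\tau}A(P_rz_\tau)dr$$
and
$$\Phi_R(z_0)+\int_0^\tau A(P_Rz_s)ds+\int_R^{T+R-\tau}A(P_rz_\tau)dr .$$
These expectations are finite by (2.5) and the bound $A(P_rz)\le2W^qp_r(0)^{q-1}$. Subtracting gives (3.2). ∎

The last bound also shows that, when $\nu>0$,
$$\Phi_R(z)\le CW^qR^\nu. \tag{3.4}$$

We need a lower bound for $J_R$. Apply Jensen's inequality to the convex nonincreasing function $s^{q-2}$, with weights $p_r(x-y)^2/p_{2r}(0)$. Since $\sum_xp_r(x-y)^2P_rw(x)\le p_r(0)P_{2r}w(y)$, this yields
$$J_R(z,y)\ge c_1\int_0^Rp_{2r}(0)\,\big(P_{2r}w(y)\big)^{q-2}\,dr, \tag{3.5}$$
where $c_1>0$ depends only on $S$.

### 3.2. The segregating regime

We say that the parameters are *segregating* if $\gamma\ge\gamma_0$ and one of the following holds.

- **(S1)** $d=1$, $\rho$ is arbitrary and $\gamma_0>0$ is arbitrary.
- **(S2)** $d=2$, $\rho>0$ and $\gamma_0>0$ is arbitrary.
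- **(S3)** $d\ge3$, $\rho>\rho_d$ and $\gamma_0=\gamma_0(d,\rho)$ is the constant found in the next proof.

From now on, constants may depend on $S,\rho,\gamma_0$. They do not depend on $\gamma\ge\gamma_0$ or on the initial state.

**Proposition 3.3.** *For segregating parameters there is $q\in(1,2]$, depending only on $d,\rho,\gamma_0$, with $\nu>0$ and with $\chi>0$ if $d\ge2$, such that for all finite initial states, $K>W_0$ and $R\ge1$,*
$$\mathbb E\int_0^\sigma A(z_s)\,ds\le CK^q, \tag{3.6}$$
$$\mathbb E\int_0^\sigma\big(A(P_Rz_s)+D_R(z_s)\big)\,ds\le CK^qR^\nu. \tag{3.7}$$

*Proof.* In case (S1) take $q=2$, so that $\nu=1/2$. Then $A(z_s)\le C\sum_x\lambda_s(x)$ and $D_R(z_s)\le CR^{1/2}\sum_x\lambda_s(x)$. Thus (2.5) gives (3.6) and the bound on $D_R$. The bound on $A(P_Rz_s)$ follows from (3.2) and (3.4) on letting $T\to\infty$.

In cases (S2) and (S3) we find $q\in(p_*,1+2/d)$ and $R_0>0$ such that, for every finite state and every site $y$,
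$$2a(z(y))\le a(P_{R_0}z(y))+\chi\gamma\,u(y)v(y)J_{R_0}(z,y). \tag{3.8}$$
The walk jumps at rate $d$, so $P_rf\ge e^{-dr}f$ for $f\ge0$. Let $L\ge1$ and consider two cases.

If $P_{R_0}w(y)\ge Lw(y)$, then
$$b(P_{R_0}z(y))\ge\tfrac12e^{-dR_0}L^{q-1}\,b(z(y)).$$

Otherwise $P_{2r}w(y)\le e^{dR_0}Lw(y)$ for all $r\le R_0/2$. With $G(R_0):=\int_0^{R_0/2}p_{2r}(0)dr$, (3.5) then gives
$$u(y)v(y)J_{R_0}(z,y)\ge c_1G(R_0)(e^{dR_0}L)^{q-2}\,b(z(y)).$$

By (3.1), inequality (3.8) therefore holds as soon as
$$c_0e^{-dR_0}L^{q-1}\ge4C_0\qquad\text{and}\qquad\chi\gamma_0c_1G(R_0)(e^{dR_0}L)^{q-2}\ge2C_0. \tag{3.9}$$

In case (S3), fix any $q\in(p_*,1+2/d)$ and $R_0=1$. Choose $L$ large, and then $\gamma_0$ large.

In case (S2), $G(\infty)=\infty$, and $\chi\to2\rho(1-\rho^2)>0$ as $q\uparrow2$. First choose $R_0$ with $2\rho(1-\rho^2)\gamma_0c_1G(R_0)>2C_0$. Next choose $L$ so that the first condition of (3.9) holds for all $q\ge3/2$. The second condition then holds for $q<2$ close enough to $2$.

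Summing (3.8) over $y$ shows that the integrand in (3.2), with $R=R_0$, is at least $A(z_s)$. Together with (3.4) this proves (3.6). Since $\chi>0$, (3.2) with general $R$ now gives (3.7). ∎

## 4. From Laplace symbols to the scaling limit

Throughout this section the parameters are segregating, and $q$ is as in Proposition 3.3.

For a finite initial state and real $N\ge1$, let $Z_t=Z^N_t=(\mathsf u_t,\mathsf v_t)$ be the image of the pair of measures $z_{N^2t}$ under $x\mapsto x/N$. Put $\mathsf w_t:=\mathsf u_t+\mathsf v_t$, and let $\lambda^N_t$ be the image of $N^2\lambda_{N^2t}$. The rescaled migration has generator $\mathcal A_N$ and semigroup $P^N_t$, both acting on functions on $\mathbb R^d$. We keep the letter $\sigma$ for the rescaled stopping time.

By Itô's formula, for $\phi$ with nonnegative coordinates in $C_b^2$, the process $\mathsf e(Z_t,\phi)$ has drift
$$\mathsf e(Z_t,\phi)\Big(-\int\mathcal A_N\phi\diamond dZ_t+2(1-\rho^2)\int\phi_1\phi_2\,d\lambda_t^N\Big). \tag{4.1}$$
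The factor in parentheses is the Laplace symbol. For two copies with different scales or rates, the branching terms of the symbols do not cancel. We show that each of them is small on average.

### 4.1. Duality on average

Fix $m>\frac{d+2}{2(q-1)}$. Let $k$ be the probability density on $\mathbb R^d$ proportional to $(1+|x|^2)^{-m}$, and put $k_\ell:=\ell^{-d}k(\cdot/\ell)$. We use this kernel because it satisfies
$$k(x+x')\ge c\,k(x)k(x'). \tag{4.2}$$

**Lemma 4.1.** *For $\ell\ge1/N$ and $K>W_0$,*
$$\mathbb E\int_0^\sigma\!\!\int_{\mathbb R^d}b(k_\ell*Z_t(x))\,dx\,dt\le CK^q\ell^{2\nu}, \tag{4.3}$$
$$\mathbb E\int_0^\sigma\!\!\int\big(\ell^d\,k_\ell*\mathsf w_t(x)\big)^{q-2}\lambda^N_t(dx)\,dt\le CK^q. \tag{4.4}$$

*Proof.* Since $2\nu=2+d-dq$, a change of variables reduces both claims to $N=1$ and $\ell\ge1$.

By (2.1), $p_{2r}\le Ck_\ell$ for $r\in[\ell^2/2,\ell^2]$. Hence (3.5) gives
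$$J_{\ell^2}(z,y)\ge c\,\ell^{2\nu}\big(\ell^dk_\ell*w(y)\big)^{q-2},$$
and (4.4) follows from (3.7).

For (4.3), put $R_j:=4^j\ell^2$ for $j\ge0$. Given $x',x''\in S$, consider the least $j$ with $|x'|^2\vee|x''|^2\le R_j$. Then (2.1) shows that
$$k_\ell(x')k_\ell(x'')\le C\sum_j2^{j(2d-2m)}p_{R_j}(x')p_{R_j}(x'').$$
It also shows that $p_{R_j}\le C2^{j(2m-d)}k_\ell$. Use the first bound on $(k_\ell*u)(k_\ell*v)$, and the second on $(k_\ell*w)^{q-2}$ in each term. This gives, on $S$,
$$b(k_\ell*z)\le C\sum_j2^{j(dq-2m(q-1))}\,b(P_{R_j}z).$$
A unit shift changes $k_\ell$ by a bounded factor, so the integral over $\mathbb R^d$ is comparable to the sum over $S$. By (3.1) and (3.7), the left side of (4.3) is at most
$$CK^q\ell^{2\nu}\sum_j2^{j(d+2-2m(q-1))}.$$
The series converges by the choice of $m$. ∎

For $y\in\mathbb R^d$ and pairs of finite measures $Z,\tilde Z$, define
$$H_y(Z,\tilde Z):=\exp\Big(-\iint k_\ell(x-x'-y)\,Z(dx)\diamond\tilde Z(dx')\Big).$$

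**Proposition 4.2.** *Let $Z$ and $\tilde Z$ be rescaled solutions with the same $d$ and $\rho$, with scales $N,\tilde N\ge1/\ell$, rates at least $\gamma_0$, and initial masses at most $M<K$. There is a function $e\ge0$ with*
$$\int_0^\infty\!\!\int_{\m«»athbb R^d}e(t,y)\,dy\,dt\le CK^{2q}\ell^{2\nu}$$
*such that, for every $y$ and a.e. $t$,*
$$\big|\mathbb EH_y(Z_t,\tilde Z_0)-\mathbb EH_y(Z_0,\tilde Z_t)\big|\le\frac{8M}K+tK^2\|(\mathcal A_N-\mathcal A_{\tilde N})k_\ell\|_\infty+e(t,y). \tag{4.5}$$

The boundary terms below are handled as in [9, Section 5.1].

*Proof.* Take $Z$ and $\tilde Z$ independent. Write $\mathcal LH_y$ and $\tilde{\mathcal L}H_y$ for the drift (4.1) in the first and in the second argument. Put
$$f(s,r):=\mathbb EH_y(Z_{s\wedge\sigma},\tilde Z_{r\wedge\tilde\sigma}).$$
Then $f_1(s,r)=\mathbb E[\mathcal LH_y(Z_s,\tilde Z_{r\wedge\tilde\sigma});s<\sigma]$, and $f_2$ is given by the symmetric formula. Both are integrable on bounded sets by (2.5), so Lemma B applies.

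Split $f_1(s,t-s)$ according to whether $t-s<\tilde\sigma$. By independence, the part with $t-s\ge\tilde\sigma$ integrates over $s\in[0,t]$ to
$$\mathbb E\big[H_y(Z_{(t-\tilde\sigma)\wedge\sigma},\tilde Z_{\tilde\sigma})-H_y(Z_0,\tilde Z_{\tilde\sigma});\,\tilde\sigma\le t\big].$$
This has modulus at most $2M/K$. The same holds for the corresponding part of $f_2$. Removing the stopping from $f(t,0)$ and $f(0,t)$ costs a further $4M/K$. What remains is
$$\int_0^t\mathbb E\big[(\mathcal L-\tilde{\mathcal L})H_y(Z_s,\tilde Z_{t-s});\ s<\sigma,\ t-s<\tilde\sigma\big]\,ds .$$
The migration terms here contribute at most the second term of (4.5).

For the branching term of $\mathcal L$, note that (4.2) gives, for every $x$,
$$|H_y(Z,\tilde Z)|\le\exp\big(-c\,\ell^d\,k_\ell*\mathsf w(x)\cdot k_\ell*\tilde{\mathsf w}(x-y)\big).$$
Since $e^{-cr}\le Cr^{q-2}$ for $r>0$, we obtain
$$|H_y(Z,\tilde Z)|\,\big(k_\ell*\tilde{\mathsf u}\cdot k_\ell*\tilde{\mathsf v}\big)(x-y)\le C\big(\ell^dk_\ell*\mathsf w(x)\big)^{q-2}\,b\big(k_\ell*\tilde Z(x-y)\big).$$
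So this branching term contributes at most
$$C\int_0^t\mathbb E\Big[\int\big(\ell^dk_\ell*\mathsf w_s(x)\big)^{q-2}b\big(k_\ell*\tilde Z_{t-s}(x-y)\big)\lambda_s^N(dx);\ s<\sigma,\ t-s<\tilde\sigma\Big]ds .$$
On integration over $y$ and $t$, this factors into (4.4) for $Z$ times (4.3) for $\tilde Z$. The branching term of $\tilde{\mathcal L}$ is symmetric. Let $e$ be the sum of the two bounds. ∎

### 4.2. Convergence

Let $\mathcal M$ be the space of pairs of finite measures on $\mathbb R^d$, with the weak topology.

**Proposition 4.3.** *There is a Markov semigroup $(Q_t)_{t>0}$ on $\mathcal M$, depending only on $d$ and $\rho$, with the following property. If $Z^n$ are rescaled solutions with scales $N_n\to\infty$, rates $\gamma_n\ge\gamma_0$ and $Z_0^n\to\mu$, then $Z_t^n$ converges in law to $Q_t(\mu,\cdot)$ for every $t>0$. The law $Q_t(\mu,\cdot)$ is weakly continuous in $\mu$ and is carried by absolutely continuous pairs.*

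*Proof.* Fix a separated test pair $\phi$. Let $M$ exceed the masses of all $Z_0^n$ and of $\phi\,dx$.

*Step 1: equicontinuity in time.* The process $\mathsf e(Z^n_s,P^{N_n}_{t+\delta-s}\phi)$ has no migration term in its drift. Stopping at $\sigma$ and using (2.5), we get
$$\big|\mathbb E\mathsf e(Z^n_{t+\delta},\phi)-\mathbb E\mathsf e(Z^n_t,P_\delta^{N_n}\phi)\big|\le\frac{4M}K+2K^2\sup_{r\le\delta}\|P_r^{N_n}\phi_1\cdot P_r^{N_n}\phi_2\|_\infty .$$
As $r\to0$, $P^N_r\phi\to\phi$ uniformly in space and in $N$, and $\phi_1\phi_2=0$. Moreover,
$$|\mathbb E\mathsf e(Z_t^n,\phi)-\mathbb E\mathsf e(Z_t^n,\phi')|\le M\big(\|\phi_1-\phi_1'\|_\infty+\|\phi_2-\phi'_2\|_\infty\big). \tag{4.6}$$
Hence the functions $t\mapsto\mathbb E\mathsf e(Z_t^n,\phi)$ are equicontinuous.

*Step 2: the Cauchy property.* Let $\tilde Z$ have rate $\gamma_0$ and scale $\tilde N$, and start it from the discretization of $\phi\,dx$. Fix $t$ and $\delta>0$. Let $\Psi(\mu')$ be the average of $\mathbb EH_y(\mu',\tilde Z_{t'})$ over $t'\in[t,t+\delta]$ and $|y|\le\delta$. The function $\Psi$ is continuous on $\mathcal M$ and does not involve $n$.

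Average (4.5) over the same set, and use Step 1 and (4.6). We find
$$
\begin{aligned}
\limsup_n\big|\mathbb E\mathsf e(Z^n_t,\phi)-\Psi(\mu)\big|\le{}&\omega(\delta)+\frac{8M}K+C\delta^{-1-d}K^{2q}\ell^{2\nu}\\
&+CM\|k_\ell*\tilde Z_0-\phi\|_\infty+(t+\delta)K^2\|(\tfrac12\Delta-\mathcal A_{\tilde N})k_\ell\|_\infty ,
\end{aligned}
$$
where $\omega(0+)=0$ and $\omega$ depends only on $\phi$ and $M$. Choose in turn $\delta$ small, $K$ large, $\ell$ small and $\tilde N$ large. The right side becomes arbitrarily small, so $\mathbb E\mathsf e(Z^n_t,\phi)$ converges.

Interlacing two sequences shows that the limit depends only on $d,\rho,\mu,t,\phi$. When $d=1$, the sequence may mix $S=\mathbb Z$ and $S=\mathbb R$.

*Step 3: convergence in law.* The mean measures of $Z_t^n$ converge weakly, so the laws are tight. Let $Z$ be a limit in law along a subsequence, and fix $r\in(1,p_*)$. By (b) and Fatou's lemma,
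$$\mathbb E\|k_\ell*Z\|_{L^r}^r\le C\|g_t*\mu\|^r_{L^r}\qquad\text{for all }\ell>0 .$$
Thus $Z$ has a density in $L^r$ almost surely. By Step 2 and Lemma 2.1, all subsequential limits have the same law, which we call $Q_t(\mu,\cdot)$.

The convergence holds along every sequence $Z_0^n\to\mu$. A diagonal argument therefore gives continuity in $\mu$. By Skorokhod representation, the convergence extends to random initial states that converge in law. The Markov property then gives $Q_sQ_t=Q_{s+t}$. ∎

We now allow infinite mass. An *admissible profile* is a pair $f$ of bounded nonnegative Borel functions on $\mathbb R^d$ that are continuous almost everywhere. Start (1.1) from $z_0(x)=f(x/N)$, and put
$$X^N_t:=N^{-d}\sum_xz_{N^2t}(x)\,\delta_{x/N}.$$
For $S=\mathbb R$, this is the solution of (1.1) with initial state $f$ and rate $N\gamma$.

**Theorem 4.4.** *For segregating parameters and admissible $f$, the finite-dimensional distributions of $(X^N_t)_{t>0}$ converge in the vague topology as $N\to\infty$. The law of the limit $X^f$ depends only on $d,\rho,f$. For compactly supported $f$, it is Markov with semigroup $Q$. For every test pair $\phi$,*
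$$\mathbb E\,\mathsf e(X^f_t,\phi)=\mathbb E\,\mathsf e(X^\phi_t,f). \tag{4.7}$$
*Each $X^f_t$ has a density $\mathsf z^f_t$. For every $\vartheta>0$, the fields $\mathsf z^{f(\vartheta\cdot)}_t(x)$ and $\mathsf z^f_{\vartheta^2t}(\vartheta x)$ define measure-valued processes with the same law.*

*Proof.* Equation (1.1) is invariant under multiplication of $z$ by a constant. So for compactly supported $f$, convergence follows from Proposition 4.3.

In general, take $0<t_1<\dots<t_n$ and test pairs $\phi^1,\dots,\phi^n$. The Markov property and (2.2) give
$$\mathbb E\prod_i\mathsf e(X^N_{t_i},\phi^i)=\mathbb E\,\mathsf e(\tilde Z^N_{t_n},f).$$
Here $\tilde Z^N$ is the rescaled solution to which the state $N^{-d}\phi^i(\cdot/N)$ is added at time $t_n-t_i$, for each $i$.

By Proposition 4.3, applied $n$ times, $\tilde Z^N_{t_n}$ converges in law to an absolutely continuous pair. The function $\mathsf e(\cdot,f)$ is continuous at such pairs, so the right side converges. First moments give tightness of $(X^N_{t_i})_i$, and the argument of Lemma 2.1 identifies the joint limit. The case $n=1$ is (4.7).

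Absolute continuity follows locally from (b), as in Step 3 above. Finally, the profile $f(\vartheta\cdot)$ at scale $\vartheta N$ and the profile $f$ at scale $N$ give the same solution of (1.1). This proves the scaling relation. ∎

### 4.3. Separation of types

**Theorem 4.5.** *Let $f$ be admissible and $t>0$. For a.e. $x$, the law of $\mathsf z^f_t(x)$ is the exit law from $\mathbb K$ of planar Brownian motion started at $g_t*f(x)$. In particular, if $f$ is not a.e. zero, then almost surely exactly one type has positive density at almost every point.*

*Proof.* Pass to the limit $N\to\infty$ in (a), and then let $\psi$ shrink to a point. By Lebesgue differentiation, for a.e. $x$,
$$\mathbb E\varphi(\mathsf z_t^f(x))=\varphi(g_t*f(x))$$
for all $\varphi$ as in (a). It therefore suffices to prove the property

**(P)** $\ \mathsf z^f_t(x)\in\partial\mathbb K$ almost surely, for a.e. $x$.

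Suppose first that $f$ has compact support, and let $M$ exceed its mass. By (4.3), (2.5) and lower semicontinuity,
$$\int_0^T\mathbb E\Big[1\wedge\int b(k_\ell*X^f_t)\,dx\Big]dt\le CK^q\ell^{2\nu}+\frac{TM}K .$$
Let $\ell\to0$ and then $K\to\infty$. Fatou's lemma shows that (P) holds for a.e. $t$.

Next, at a fixed $t$, (P) is preserved under bounded a.e. convergence $f_n\to f$ of admissible profiles. To see this, apply (4.7) with $\phi=\zeta\psi$, where $\zeta\in\mathbb K$ and $\psi$ shrinks to the point $x$. For a.e. $x$ we get
$$\big|\mathbb Ee^{-\mathsf z_t^{f_n}(x)\diamond\zeta}-\mathbb Ee^{-\mathsf z_t^{f}(x)\diamond\zeta}\big|\le C|\zeta|\;g_t*|f_n-f|(x)\longrightarrow0 .$$
The laws of $\mathsf z_t^{f_n}(x)$ are tight by first moments. Hence they converge weakly to the law of $\mathsf z^f_t(x)$, and $\partial\mathbb K$ is closed.

Now fix $t$ and a compactly supported $f$. By scaling, $f(\vartheta\cdot)$ satisfies (P) at time $t$ for a.e. $\vartheta$. Letting $\vartheta\to1$ along such values gives (P) for $f$. Truncation then gives (P) for every admissible profile. ∎

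The next result extends to all $\rho$ the description of the interface known for negative correlations [2, 11]. Write $\mathsf N$ for the standard normal distribution function.

**Corollary 4.6.** *Let $d=1$ and $f=(\mathbf 1_{(-\infty,0)},\mathbf 1_{[0,\infty)})$. For each $t>0$ there is almost surely a point $I_t$ such that the two types have supports $(-\infty,I_t]$ and $[I_t,\infty)$. Moreover,*
$$\mathbb P(I_t>x)=\frac12+\frac1{2\alpha}\arctan\Big(\big(1-2\mathsf N(x/\sqrt t)\big)\tan\alpha\Big).$$

*Proof.* The limit does not depend on $S$, so we work on $\mathbb Z$. Start from $N^{-1}f_n(\cdot/N)$, where $f_n:=f\mathbf 1_{[-n,n]}$, and put
$$Y_t:=\sum_{x,y}(x-y)_+u_t(x)v_t(y).$$
The weight $(x-y)_+$ vanishes on the diagonal, and $(\mathcal A_x+\mathcal A_y)(x-y)_+=\mathbf 1_{\{x=y\}}$. So $Y-\Lambda/\gamma$ is a local martingale started at zero, and (2.5) gives $\mathbb EY_{t\wedge\sigma}\le K^2/\gamma$.

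Rescaling divides $Y$ by $N$. Hence in $X_t^{f_n}$ the support of the first type lies weakly to the left of the support of the second. This property is vaguely closed, and $X_t^{f_n}\to X^f_t$ in law by (4.7). By Theorem 4.5 the two supports cover $\mathbb R$, so they are separated by a single point $I_t\in[-\infty,\infty]$.

Brownian motion started at $z\in\mathbb K$ exits through the ray $\{v=0\}$ with probability $\frac12+\frac{\arg z}{2\alpha}$. Taking $z=g_t*f(x)$ gives the formula for a.e. $x$, and then for all $x$ by monotonicity. The formula shows that $I_t$ is finite. ∎

## 5. Coexistence and the critical correlation

**Theorem 5.1.** *Let $S=\mathbb Z^d$ with $d\ge3$.*

1. *Suppose $0\le\rho<\rho_d$, and let $\gamma>0$ be arbitrary. Every finite initial state with $U_0V_0>0$ satisfies $\mathbb P(U_\infty V_\infty>0)>0$. For every admissible $f$ and $t>0$, $X^N_t\to(g_t*f)\,dx$ vaguely in probability.*
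2. *Suppose $\rho>\rho_d$ and $\gamma\ge\gamma_0(d,\rho)$. Every finite initial state satisfies $U_\infty V_\infty=0$ almost surely.*

Coexistence at small rates is known from second moments. So for $\rho>\rho_d$ the behaviour of the model does change with $\gamma$, whereas for $0<\rho<\rho_d$ coexistence persists at every rate.

*Proof of part 1.* Take $q=p_*$, which lies in $(1+2/d,2]$. Then $\chi=0$, and $a(\xi)$ is a nonnegative local martingale. Hence $\mathbb Ea(z_t(x))\le a(P_tz_0(x))$.

Since $w_t(x)\le W_t$, (3.1) gives $A(z_t)\ge c_0W_t^{q-2}\sum_xu_t(x)v_t(x)$. Summing over $x$ and integrating over $t$, we obtain
$$\mathbb E\int_0^\infty W_t^{q-2}\,d\Lambda_t\le C\gamma\,\Phi_\infty(z_0). \tag{5.1}$$
Because $q>1+2/d$,
$$\Phi_\infty(z_0)\le2W_0\int_0^\infty\big(\|w_0\|_\infty\wedge CW_0r^{-d/2}\big)^{q-1}dr\le CW_0^{1+2/d}\,\|w_0\|_\infty^{\,q-1-2/d}. \tag{5.2}$$

We have $d\langle W\rangle=2(1+\rho)\,d\Lambda$. So Itô's formula, (5.1) and Doob's inequality show that $\sup_tW_t\in L^q$. The local martingale $a(U_t,V_t)\le2W_t^q$ is therefore uniformly integrable, and
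$$\mathbb Ea(U_\infty,V_\infty)=a(U_0,V_0)>0 .$$
As $a$ vanishes on $\partial\mathbb K$, coexistence has positive probability.

For the scaling limit, let $\phi$ be a test pair, and start a dual solution $\tilde z$ from $N^{-d}\phi(\cdot/N)$. Its initial mass is bounded and its initial supremum tends to zero. By (5.1), (5.2) and (2.5), $\tilde\Lambda_\infty\to0$ in probability.

Consequently the martingales (2.3) for $\tilde z$, with $\psi=f_i(\cdot/N)$ and terminal time $N^2t$, are asymptotically constant. By (2.2) and the central limit theorem,
$$\mathbb E\,\mathsf e(X_t^N,\phi)\longrightarrow\exp\Big(-\int\phi\diamond(g_t*f)\,dx\Big).$$
Tightness and Lemma 2.1 complete the proof. ∎

*Proof of part 2.* Take $q$ from Proposition 3.3, so that $\chi>0$ and $\nu>0$. Let $K=2W_0$. By (3.3),
$$a(P_tz_0(x))\le\mathbb Ea\big(P_{t-t\wedge\sigma}z_{t\wedge\sigma}(x)\big).$$
Sum over $x$ and integrate over $t\le T$. With (3.6) and (3.4) this gives
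$$\Phi_T(z_0)\le\mathbb E\int_0^\sigma A(z_s)ds+\mathbb E[\Phi_T(z_\sigma);\sigma<T]\le CK^q+CK^qT^\nu\,\mathbb P(\sigma<\infty).$$

For all large $r$ and $|x|\le\sqrt r/2$, (2.1) gives $P_ru_0(x)\ge cr^{-d/2}U_0$ and $P_rv_0(x)\ge cr^{-d/2}V_0$. Since $b$ is increasing, it follows that
$$\liminf_{T\to\infty}T^{-\nu}\Phi_T(z_0)\ge c\,b(U_0,V_0).$$
Dividing the previous estimate by $T^\nu$ and letting $T\to\infty$, we get
$$\mathbb P\big(\sup_sW_s\ge2W_0\big)\ge c\,U_0V_0/W_0^2 ,$$
with $c$ independent of the initial state. By the Markov property,
$$\mathbb P\big(\sup_{s\ge t}W_s\ge2W_t\big)\ge c\,\mathbb E\big[U_tV_t/W_t^2\big].$$
By (c), the left side tends to zero as $t\to\infty$, and the right side tends to $c\,\mathbb E[U_\infty V_\infty/W_\infty^2]$. Hence $U_\infty V_\infty=0$ almost surely. ∎

Two points are not decided by our arguments.

**Question 5.2.** Let $d\ge3$. Does coexistence hold at every rate when $\rho=\rho_d$? For $\rho>\rho_d$, is the set of rates that allow coexistence an interval?

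## References

[1] J. Blath, L. Döring and A. Etheridge. On the moments and the interface of the symbiotic branching model. *Ann. Probab.* 39, 2011.

[2] J. Blath, M. Hammer and M. Ortgiese. The scaling limit of the interface of the continuous-space symbiotic branching model. *Ann. Probab.* 44, 2016.

[3] D. A. Dawson, A. M. Etheridge, K. Fleischmann, L. Mytnik, E. A. Perkins and J. Xiong. Mutually catalytic branching in the plane: finite measure states. *Ann. Probab.* 30, 2002.

[4] D. A. Dawson and E. A. Perkins. Long-time behavior and coexistence in a mutually catalytic branching model. *Ann. Probab.* 26, 1998.

[5] L. Döring and L. Mytnik. Mutually catalytic branching processes and voter processes with strength of opinion. *ALEA Lat. Am. J. Probab. Math. Stat.* 9, 2012.

[6] L. Döring and L. Mytnik. Longtime behavior for mutually catalytic branching with negative correlations. In *Advances in Superprocesses and Nonlinear PDEs*. Springer, 2013.

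[7] A. M. Etheridge and K. Fleischmann. Compact interface property for symbiotic branching. *Stochastic Process. Appl.* 114, 2004.

[8] S. N. Ethier and T. G. Kurtz. *Markov Processes: Characterization and Convergence*. Wiley, 1986.

[9] C. Foucart and M. Vidmar. Positive Markov processes in Laplace duality. arXiv preprint, 2025.

[10] M. Hammer and M. Ortgiese. The infinite rate symbiotic branching model: from discrete to continuous space. arXiv preprint, 2015.

[11] M. Hammer, M. Ortgiese and F. Völlering. A new look at duality for the symbiotic branching model. *Ann. Probab.* 46, 2018.

[12] S. Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv preprint, 2022.

[13] A. Klenke and L. Mytnik. Infinite rate mutually catalytic branching in infinitely many colonies: the longtime behavior. *Ann. Probab.* 40, 2012.

[14] L. Mytnik. Uniqueness for a mutually catalytic branching model. *Probab. Theory Related Fields* 112, 1998.
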